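\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Sl}{Sl}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{mthm}{Main Theorem}

\begin{document}

\title[Calabi-Yau varieties with large Picard number]{Finiteness of Calabi-Yau varieties with large Picard number}
\author{Claude}
\date{Autonomous unpublished manuscript}

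\begin{abstract}
Yau's conjecture predicts that Calabi-Yau manifolds of a given dimension form finitely many families. We prove its birational version, in every dimension $n\geq 3$, for each Picard number larger than $C^n$, where $C$ is an absolute constant. There are examples whose Picard number is doubly exponential in $n$. No fibration, degeneration or polarization is assumed to be given. We show that a Calabi-Yau variety without divisors of small degree carries a nef class which isolates the diagonal, and we use this class and the Hodge-Riemann relations to bound the Picard number.
\end{abstract}

\maketitle

\section{Introduction}

Geometric transitions produce new Calabi-Yau varieties from old ones, and Reid \cite{Reid} proposed that they should organize all Calabi-Yau threefolds into a single web. Casta\~no-Bernard and Matessi \cite{CBM} translate conifold transitions into operations on tropical manifolds, and in this way they construct new families together with their mirrors. Behind all such constructions lies the question of whether the supply of families is finite. Yau conjectured that it is. The difficulty is that a Calabi-Yau variety has no preferred polarization, so one has to produce a divisor of bounded volume from nothing.

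The resolution in a transition raises the Picard number $\rho$. In this article we treat the end of the web where $\rho$ is large, in all dimensions. Our Calabi-Yau varieties are irreducible and may have terminal singularities (Definition \ref{cy}). They include the simply connected projective manifolds with trivial canonical bundle and $h^{p,0}=0$ for $0<p<n$.

\begin{mthm}
There is an absolute constant $C$ with the following property. For every $n\geq 3$ and every integer $\rho>C^n$, the Calabi-Yau varieties of dimension $n$ and Picard number $\rho$ are birational to the fibres of finitely many projective families.
\end{mthm}

Theorem \ref{main} is a more precise form. It follows that the Calabi-Yau manifolds with such a Picard number have only finitely many Hodge diamonds (Corollary \ref{hodge}). In dimension $n$ there are Calabi-Yau varieties with $\rho>2^{2^{n-1}}$ (Example \ref{sylvester}). So, for large $n$, the values which we leave out are a very short initial part of the range of Picard numbers.

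We do not prove the whole conjecture. The theorem says nothing about small Picard numbers, and the number of families is allowed to depend on $\rho$. The constant $C$ is effective but large, and we make no claim that the theorem applies to any known threefold.

\subsection{Fibrations.} Most finiteness theorems for Calabi-Yau varieties assume a fibration. Gross \cite{Gross} proved birational boundedness of elliptic threefolds, and Filipazzi, Hacon and Svaldi \cite{FHS} proved their boundedness. In higher dimension, Birkar, Di Cerbo and Svaldi \cite{BDCS} treat elliptic fibrations with a rational section. Engel, Filipazzi, Greer, Mauri and Svaldi \cite{EFGMS} treat fibrations in abelian varieties, fibrations in symplectic varieties of a fixed deformation class, and all fibred threefolds. See also \cite{FX} for fourfolds. Examples suggest that a large Picard number forces a fibration, but this is not known. Moreover, in dimension at least four, these results do not cover fibrations whose fibres are themselves Calabi-Yau varieties. Our argument does not look for a fibration.

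\subsection{Cones and Picard numbers.} Nikulin and Shokurov \cite{Nik} showed that a large Picard number restricts the nef cone of a Calabi-Yau threefold. Recently Xu \cite{Xu} obtained uniform bounds for Picard numbers, and in particular for all Hodge numbers of strict Calabi-Yau threefolds. Such bounds do not bound the number of families, and they complement our result: in any dimension where $\rho$ is bounded, the Main Theorem gives one finite list for all $\rho>C^n$ together. In another direction, Li \cite{Li} proves finiteness for the Calabi-Yau threefolds on a fixed simply connected six-manifold with $b_2\geq 3$.

\subsection{Summary of the results.} By a theorem of Birkar \cite{Bir} it is enough to find a big divisor of bounded volume. If there is none, then some minimal model has an ample class $\alpha$ of volume one for which every nonzero pseudoeffective integral class has very large degree (Proposition \ref{choice}). We call such a class \emph{sparse}. The idea of rescaling an extremal big divisor to volume one, so that all other divisors become large, appears in \cite{Xu}. The core of the article is Theorem \ref{core}, which says that a variety with a sufficiently sparse class has $\rho\leq C^n$.

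In Section \ref{jets} we show that, for a sparse class, divisors on bundles of volume preserving jets have small multiplicities. This uses a Tannakian holonomy group in the spirit of Balaji and Koll\'ar \cite{BK}. In Section \ref{diag} we construct a section on $X\times X$ vanishing to almost maximal order on the diagonal. In Section \ref{nagata} we prove that a divisor proportional to $\alpha$ cannot have large multiplicity along a curve, outside a set of codimension two. Here we differentiate families of divisors as Ein, K\"uchle and Lazarsfeld do in \cite{EKL}. In Section \ref{cone} we show that the movable cone contains a ball of definite size around $\alpha$. These results are combined in Section \ref{picard}. The diagonal has trace $\rho-1$ on the primitive divisor classes, and the Hodge-Riemann relations bound this trace by $C^n\rho^{3/4}$. The model for this last step is the Castelnuovo-Weil inequality for correspondences on a curve.

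\subsection*{Notations.} We work over $\C$ and $n\geq 3$. The smooth locus of $X$ is $X^\circ$, with tangent and cotangent bundles $T$ and $\Omega$. The closed cone of pseudoeffective classes in $N^1(X)_\R$ is $\Eff$. The letter $C$ denotes an absolute constant, which may change from line to line.

\section{Sparse polarizations}

\subsection{Calabi-Yau varieties.}

\begin{defi}\label{cy}
A \emph{Calabi-Yau variety} is a projective variety $X$ of dimension $n$, with $\Q$-factorial terminal singularities and $K_X\sim 0$, such that no finite cover of $X$ which is \'etale in codimension one has a nonzero reflexive $p$-form with $0<p<n$. A \emph{minimal model} of $X$ is a $\Q$-factorial projective variety isomorphic to $X$ in codimension one.
\end{defi}

Minimal models of $X$ are again Calabi-Yau. They share with $X$ the cone $\Eff$, the volume function and the lattice $\Lambda\subset N^1(X)_\R$ of classes of Weil divisors. Even if $X$ is smooth they may be singular, in codimension at least three. We use the following facts.
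\begin{itemize}
\item[(F1)] Every torsion free quotient of a tensor power of $\Omega$ has pseudoeffective first Chern class. This is the theorem of Campana and P\u aun \cite{CP}, applied to a resolution of $X$.
\item[(F2)] On $X^\circ$ there is a Ricci-flat K\"ahler metric with holonomy $\mathrm{SU}(n)$ for which all holomorphic tensors are parallel. The same holds on the covers in Definition \ref{cy} \cite{GGK}.
\item[(F3)] We have $c_2(X)\cdot\alpha^{n-2}\neq0$ for every ample rational class $\alpha$, since otherwise one of these covers would be an abelian variety \cite{GKP}. In particular $T$ has no holomorphic connection.
\item[(F4)] For every big class $\gamma$ one can run a $\gamma$-minimal model program, ending with a model on which $\gamma$ is semiample. Finitely many models suffice when $\gamma$ varies in a compact set of big classes \cite{BCHM}.
\item[(F5)] The volume is $C^1$ on the big cone \cite{BFJ}. If $\gamma$ is nef and big, then $d\vol_\gamma(L)=n\,\gamma^{n-1}L$.
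\end{itemize}

\begin{lem}\label{model}
If $\gamma$ is big and $d\vol_\gamma>0$ on $\Eff-\{0\}$, then $\gamma$ is nef on a minimal model of $X$.
\end{lem}

\begin{proof}
If the program in (F4) contracts a divisor $G$, then $\vol(\gamma+uG)$ is constant for $u\geq0$. This contradicts the hypothesis.
\end{proof}

\subsection{The choice of a polarization.} A \emph{polarization} is a positive real multiple $\alpha$ of an ample Cartier class, normalized by $\alpha^n=1$. We put $\deg Z=\alpha^{\dim Z}\cdot Z$ for a cycle or a divisor class $Z$. When we speak of sections of $m\alpha$, the real number $m$ is such that $m\alpha$ is an integral multiple of that Cartier class.

\begin{defi}
A polarization is \emph{$R$-sparse} if $\deg L\geq R$ for every nonzero $L\in\Lambda\cap\Eff$.
\end{defi}

\begin{prop}\label{choice}
Given $n$, $\rho$ and $R$, there is a number $v$ with the following property. If $X$ is Calabi-Yau with Picard number $\rho$, and every big class in $\Lambda$ has volume larger than $v$, then some minimal model of $X$ has an $R$-sparse polarization.
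\end{prop}

\begin{proof}
Take a linear function which is positive on $\Eff-\{0\}$ and injective on $\Lambda$, and let $A$ minimize it among the big classes in $\Lambda$. Consider the norm whose unit ball is $\{L \mid A\pm L\in\Eff\}$. A nonzero $L\in\Lambda$ has norm at least $1$, because $A+L$ and $A-L$ cannot both be big. By the transference theorem \cite[Chapter XI]{Cas}, every point of the dual space is within a distance $c=c(\rho)$ of $\Lambda^*$, for the dual norm.

The dual unit ball is the convex hull of $\pm K$, where $K=\{\xi\in\Eff^\vee\mid\xi(A)=1\}$. The centroid $\xi_0$ of $K$ satisfies $\rho\,\xi_0-K\subset\Eff^\vee$. Choose $\xi\in\Lambda^*$ within distance $c$ of $(\rho c+1)\xi_0$. Then $\xi-\xi_0\in\Eff^\vee$, so $\xi$ is positive on $\Eff-\{0\}$. Hence $\xi(L)\geq1$ for all nonzero $L\in\Lambda\cap\Eff$, while $\xi(A)\leq c':=\rho c+c+1$.

Let $\gamma$ minimize $\xi$ among the classes of volume one. By (F5) and homogeneity, $d\vol_\gamma=n\,\xi/\xi(\gamma)$, and $\xi(\gamma)\leq c'v^{-1/n}$. By Lemma \ref{model} there is a minimal model on which $\gamma$ is nef. There $\gamma^{n-1}L\geq v^{1/n}\xi(L)/c'$ for all $L\in\Eff$. A polarization close to $\gamma$ satisfies this inequality with half the constant. So $v=(2c'R)^n$ works.
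\end{proof}

Sections \ref{jets}--\ref{picard} are devoted to the proof of the following

\begin{thm}\label{core}
There are an absolute constant $C$ and a number $R=R(n)$ such that every Calabi-Yau variety of dimension $n$ with an $R$-sparse polarization has $\rho\leq C^n$.
\end{thm}

In these sections $\alpha$ is an $R$-sparse polarization of $X$. The phrase ``for $R$ large'' refers to a bound which depends only on $n$ and on the data named in the statement, and never on $X$ or $\rho$.

\section{Jets and multiplicities}\label{jets}

\subsection{Volume preserving jets.} Let $G_k$ be the group of $k$-jets of automorphisms of $(\C^n,0)$ preserving the standard volume form, so that $G_1=\Sl_n$. The $k$-jets of volume preserving maps $\varphi:(\C^n,0)\to X^\circ$ form a principal $G_k$-bundle $P_k\to X^\circ$. If $G_k$ acts on a vector space or a variety $U$, we write $U_X$ for the associated bundle.

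\begin{lem}\label{tannaka}
Let $U$ be a finite dimensional $G_k$-module and $\mathcal G\subset U_X$ a coherent subsheaf. Then $-c_1(\mathcal G)\in\Eff$. If $c_1(\mathcal G)\equiv0$, then $\mathcal G$ coincides in codimension one with $U'_X$ for a submodule $U'\subset U$.
\end{lem}

\begin{proof}
The bundle $U_X$ has a filtration whose quotients come from irreducible $\Sl_n$-modules. These are summands of tensor powers of $\Omega$, so the first claim follows from (F1). In particular $U_X$ is $\alpha$-semistable of slope zero, and a subsheaf with $c_1\equiv0$ is saturated in codimension one.

Suppose first that $U$ is an irreducible $\Sl_n$-module. The determinant of a saturated subsheaf of slope zero is numerically trivial, hence torsion, hence trivial on a cover as in Definition \ref{cy}. By (F2) the subsheaf is parallel, so it is $0$ or $U_X$. Thus $U_X$ is stable.

The reflexive semistable sheaves of slope zero form a Tannakian category. The subcategory generated by all the $U_X$ has a tensor generator, so it is the category of representations of an algebraic group over $\C$ \cite{Del}. The functor $U\mapsto U_X$ corresponds to a homomorphism from this group to $G_k$. Let $H$ be its image. The second claim follows if $H=G_k$.

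By the previous paragraph, $H$ acts irreducibly on every irreducible $\Sl_n$-module, so it surjects onto $\Sl_n$. After a conjugation we may assume $H\supset\Sl_n$. The Lie algebra of the unipotent radical of $G_k$ is $\mathfrak s_2\oplus\dots\oplus\mathfrak s_k$, where $\mathfrak s_d$ consists of the divergence free vector fields with homogeneous coefficients of degree $d$. The $\mathfrak s_d$ are irreducible and pairwise non-isomorphic, and $[\mathfrak s_2,\mathfrak s_d]=\mathfrak s_{d+1}$. Therefore, if $H\neq G_k$, the image of $H$ in $G_2$ is $\Sl_n$. In that case the sequence of $H$-modules
\[0\to\mm^2/\mm^3\to\mm/\mm^3\to\mm/\mm^2\to0\]
splits, where $\mm$ is the maximal ideal of $0\in\C^n$. So the associated sequence of bundles splits. A splitting is a holomorphic connection on $\Omega$, contradicting (F3).
\end{proof}

By the theorem of Mehta and Ramanathan, $T$ restricts to a semistable bundle on a general complete intersection curve $\Gamma\subset X^\circ$ of high degree, of class proportional to $\alpha^{n-1}$. Then every $U_X|_\Gamma$ is semistable of degree zero, hence nef.

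\subsection{Multiplicities.}

\begin{prop}\label{small}
Let $M$ be a smooth projective $G_k$-variety with a dense orbit $M_0$, let $H$ be a linearized line bundle on $M$ and let $\delta>0$. For $R$ large the following holds. If $l\geq0$, $m>0$ and $\sigma$ is a nonzero section of $lH+m\alpha$ on $M_X$, then there is a closed set of codimension at least two in $X$, over whose complement
\[\mult_z\sigma<\delta(l+m)\quad\text{for all }z\in(M_0)_X.\]
\end{prop}

\begin{proof}
Let $\pi:M_X\to X^\circ$ be the projection, $\lambda=\dim M_X/\delta$, and $\mathcal J$ the multiplier ideal of $D=\frac{\lambda}{l+m}\operatorname{div}\sigma$. It is enough to show that $\mathcal J$ is trivial at the points in question.

Fix a linearized very ample $H_1$ on $M$. Take a multiple $H'$ of $H_1$ such that $H'-K_M-xH-(\dim M)H_1$ is ample for all $x\in[0,\lambda]$. Put $U=H^0(M,H')$ and
\[\mathcal G=\pi_*(H'\otimes\mathcal J)\subset U_X.\]
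By relative Nadel vanishing and Castelnuovo-Mumford regularity \cite{Laz}, the higher direct images of $H'\otimes\mathcal J$ vanish and $\pi^*\mathcal G$ generates $H'\otimes\mathcal J$. The formation of $\mathcal J$ and of $\mathcal G$ commutes with restriction to the general curve $\Gamma$. Over $\Gamma$ we have
\[H'-K_M\equiv D+(H'-K_M-xH)-x'\alpha,\qquad x,x'\in[0,\lambda],\]
where $K_M$ stands for the relative canonical class. The middle term is relatively ample. It is also nef, since a linearized very ample bundle is a quotient of the pullback of a nef bundle on $\Gamma$.

We now use positivity of direct images \cite{PT}: for a projective fibration, the direct image of the relative canonical bundle, twisted by a line bundle with a semipositive singular metric and by its multiplier ideal, has a canonical semipositive singular metric. We apply this locally on $\Gamma$, after adding to the weight a potential for a class slightly larger than $\lambda\alpha$. It gives $\deg(\mathcal G|_\Gamma)\geq-\lambda\,(\alpha\cdot\Gamma)\rk\mathcal G$, that is,
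\[\deg(-c_1(\mathcal G))\leq\lambda\dim U.\]
If $R>\lambda\dim U$, then $c_1(\mathcal G)\equiv0$ by sparseness. By Lemma \ref{tannaka}, $\mathcal G=U'_X$ in codimension one, for a nonzero submodule $U'$. The base locus of $U'$ is a proper invariant closed subset of $M$, so it misses $M_0$.
\end{proof}

We will often use the next lemma, which is \cite[Lemma 2.1]{EKL}.

\begin{lem}\label{ekl}
Let $D$ be an effective divisor in a product $Y\times B$ of smooth varieties, and $Z$ a subvariety dominating $B$. For general $b\in B$, the multiplicity of $D_b$ along each component of $Z_b$ equals $\mult_ZD$.
\end{lem}

\section{A section vanishing on the diagonal}\label{diag}

From now on $N=8^nn$ and $\kappa=4n(N+1)$.

\begin{lem}\label{section}
For all large $m$ there is a nonzero section $s(p,q)$ of $Nm\alpha\boxtimes m\alpha$ on $X\times X$ whose order of vanishing $\nu$ along the diagonal is at least $(1-1/N)m$.
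\end{lem}

\begin{proof}
Write $\Gamma=H_1\cap\dots\cap H_{n-1}$ with $H_i\in|d\alpha|$. Filter the sections of $S^j\Omega\otimes l\alpha$ by their successive orders of vanishing $i_1,\dots,i_{n-1}$ along the flag $H_1\supset H_1\cap H_2\supset\cdots$. The leading terms are sections on $\Gamma$ of a semistable bundle of slope $\mu=(l-d\sum i_a)\,\alpha\cdot\Gamma$. Such a bundle has no sections if $\mu<0$, and at most $\mu+1$ times its rank otherwise. Summing, we get
\[h^0(X^\circ,S^j\Omega\otimes l\alpha)\leq\big(l^n/n!+O(l^{n-1})\big)\rk S^j\Omega,\]
uniformly in $j$. We take $l=(N+1)m$ and sum over $j<(1-1/N)m$. The required vanishing imposes at most $((N-1/N)^n+o(1))\,m^{2n}/n!^2$ conditions. The space of sections has dimension $(N^n+o(1))\,m^{2n}/n!^2$.
\end{proof}

Fix such a section. Its leading term $\sigma$ is a section of $\OO(\nu)\otimes(N+1)m\alpha$ on the bundle $\PP(T)$ of tangent lines. Apply Proposition \ref{small} with $M=\PP^{n-1}$. For $R$ large, there is a closed set $\Sigma_0\subset X$ of codimension at least two such that
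\begin{equation}\label{sigma}
\mult_z\sigma<\nu/2N\quad\text{for all $z$ over }X^\circ-\Sigma_0.
\end{equation}

For $y\in N^1(X)_\R$ put $\|y\|^2=2(\deg y)^2-y^2\alpha^{n-2}$. By the Hodge index theorem this is a Euclidean norm, and $|yy'\alpha^{n-2}|\leq\|y\|\,\|y'\|$.

\begin{lem}\label{conseq}
For $R$ large we have the following.
\begin{itemize}
\item[i)] Let $p\in X$ be general and $\lfloor\nu/N\rfloor\leq k\leq\nu/2$. The derivatives of $s$ in the first variable at $p$, of order at most $k$, span a subsystem of $|m\alpha|$. On the blow-up of $p$, near the exceptional divisor $E$, its base ideal is $\OO(-(\nu-k)E)$.
\item[ii)] If $p$ is general, then $\mult_pZ\leq4^n\deg Z$ for every effective cycle $Z$.
\item[iii)] The twisted bundle $T\langle\kappa\alpha\rangle$ is nef on every complete curve in $X^\circ$ which is not contained in $\Sigma_0$.
\item[iv)] For all $L\in\Eff$ and $\beta\in N^1(X)_\R$,
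\[\|L\|\leq2\deg L\qquad\text{and}\qquad\beta^2L\,\alpha^{n-3}\leq4\|\beta\|^2\deg L.\]
\end{itemize}
\end{lem}

\begin{proof}
The derivatives in (i) vanish at $q=p$ to order at least $\nu-k$. Their terms of that degree include, up to sign, all $k$-th derivatives of the form $\sigma_p$. These have no common zero on $\PP^{n-1}$, by (\ref{sigma}) and Lemma \ref{ekl}. This proves (i). With $k=\lfloor\nu/2\rfloor$ it shows that the Seshadri constant of $\alpha$ at $p$ is at least $1/4$, which gives (ii).

For (iii), we divide all degrees on a curve by its $\alpha$-degree. Let $\mu\geq0$ be the maximal slope of $T$ on the normalization of the given curve. The maximal slope of $\Omega$ is then at most $(n-1)\mu$. For every $\epsilon>0$, some finite cover of the curve carries a line subbundle of $T$ of degree at least $\mu-\epsilon$, and hence maps to $\PP(T)$. The cotangent bundle of $\PP(T)$ is an extension of a subbundle of $\Omega\otimes\OO(-1)$ by $\Omega$, so its maximal slope on this cover is at most $n\mu$. Let $j<\nu/2n$ be the multiplicity of $\sigma$ along the image curve. The $j$-jet of $\sigma$ is a nonzero section of $S^j\Omega_{\PP(T)}\otimes\OO(\nu)\otimes(N+1)m\alpha$ on the cover. Therefore
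\[0\leq\nu\mu/2-\nu(\mu-\epsilon)+(N+1)m.\]
So $\mu\leq4(N+1)$, and the minimal slope of $T$ is at least $-\kappa$.

It is enough to prove (iv) for a prime divisor $L$. Cut it with $n-2$ general members of a multiple of $\alpha$. On the resulting curve the map $T\to\OO(L)$ is nonzero, so (iii) gives $L^2\alpha^{n-2}\geq-\kappa\deg L$. If $R\geq\kappa$, it follows that $\|L\|^2\leq3(\deg L)^2$. The Hodge index theorem on $L$ gives $(\beta^2L\alpha^{n-3})\deg L\leq(\beta L\alpha^{n-2})^2\leq\|\beta\|^2\|L\|^2$.
\end{proof}

\section{Multiplicities along subvarieties}\label{nagata}

\begin{prop}\label{nag}
Let $\delta\in(0,1)$. For $R$ large there is a countable union $\Sigma\subset X$ of closed sets of codimension at least two, such that
\[\mult_FD<\delta m\]
for all $m$, all $D\in|m\alpha|$ and all subvarieties $F\not\subset\Sigma$ of positive dimension.
\end{prop}

\begin{proof}
We use descending induction on $f=\dim F$, for all $\delta$ at once. If $f=n-1$, then $R\mult_FD\leq m$. So let $1\leq f\leq n-2$. Put $c=2^{-n-3}\delta$, fix an integer $w>4^n(2/c)^{n+1}$ and let $k=w^2$. We include in $\Sigma$ the singular locus, and the sets given by the induction for larger dimensions and for $c/2$ in place of $\delta$.

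Write the coordinates of $\C^n$ as $(x,y)=(x_1,\dots,x_f,y_1,\dots,y_{n-f})$. For $\varphi\in P_k$ and $j\leq k$, let $v_{\varphi,j}$ be the monomial valuation centred at $\varphi(0)$ for which the $x_i$ have weight $1$ and the $y_i$ have weight $j$. It depends only on the $(j-1)$-jet of $\varphi$, for $j\geq2$. Its initial forms depend only on the $j$-jet.

\medskip

{\it Step 1: comparing a special jet with a general one.} Fix $m$ and let $d=h^0(m\alpha)$. Let $a_1(\varphi)\leq\dots\leq a_d(\varphi)$ be the jumps, with multiplicity, of the filtration of $H^0(m\alpha)$ by $v_{\varphi,k}$. Let $a_i$ be their values for general $\varphi$. We claim that, for $R$ large, if $a_d\leq ckm$ then
\begin{equation}\label{jumps}
\textstyle\sum_ia_i(\varphi)\leq2ckmd
\end{equation}
whenever $\varphi(0)$ lies outside a closed set of codimension at least two. We add these sets, one for each $m$, to $\Sigma$.

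Let $s_1,\dots,s_d$ be a basis of $H^0(m\alpha)$. We can choose monomials $\mu_i$ of weight $a_i$ such that
\[\mathcal W(\varphi)=\det\big(\text{coefficient of $\mu_i$ in }\varphi^*s_j\big)\]
is not identically zero. For general $\varphi$, and a basis adapted to the filtration, this matrix is block triangular and its diagonal blocks involve only initial forms. So $\mathcal W$ depends only on the $k$-jet of $\varphi$, and it is a section of $dm\alpha$ on $P_k$. It is a polynomial of degree at most $l=\sum a_i\leq ckmd$ in the Taylor coefficients of $\varphi$.

Embed $G_k$ in the space $U$ of endomorphisms of $\mm/\mm^{k+1}$. Let $M$ be an equivariant resolution of its closure in $\PP(U\oplus\C)$, and $H$ the pullback of $\OO(1)$. Then $\mathcal W$ is a section of $lH+dm\alpha$ on $M_X$. By Proposition \ref{small}, for $R$ large we have $\mult_\varphi\mathcal W\leq cmd$ over the complement of a set of codimension at least two.

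On the other hand, given $\varphi$, choose the basis with $v_{\varphi,k}(s_j)=a_j(\varphi)$. Along an arc $\varphi_\tau$ through $\varphi$, the series $\varphi_\tau^*s_j$ is obtained from $\varphi^*s_j$ by a substitution which is the identity modulo $\tau$. A derivative lowers weights by at most $k$, so the coefficient of $\tau^e$ has weight at least $a_j(\varphi)-ek$. Thus the $(i,j)$ entry of the matrix vanishes at $\varphi$ to order at least $(a_j(\varphi)-a_i)/k$. Hence $k\mult_\varphi\mathcal W\geq\sum a_i(\varphi)-\sum a_i$, and (\ref{jumps}) follows.

\medskip

{\it Step 2: a linear system for every general jet.} Suppose that the proposition fails for some $F\not\subset\Sigma$ of dimension $f$ and some $D\in|m_0\alpha|$. At a smooth point of $F$ outside $\Sigma$, choose volume preserving coordinates $\varphi$ with $F=\{y=0\}$. Let $m=2jm_0$ with $j$ large. The members of $jD+|m\alpha/2|$ span a space of dimension $(2^{-n}+o(1))d$, on which $v_{\varphi,k}\geq\delta km/2$. This violates (\ref{jumps}). So $a_d>ckm$ for this $m$.

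Therefore, on a dense open set $B\subset P_k$, there is a family of nonzero sections $s_\varphi\in H^0(m\alpha)$ with $v_{\varphi,k}(s_\varphi)\geq ckm$. Let $V_\varphi\subset H^0(m\alpha)$ be spanned by its derivatives with respect to $\varphi$ of order at most $cm/2$. As in Step 1,
\begin{equation}\label{order}
v_{\varphi,k}\geq ckm/2,\quad\text{and hence}\quad v_{\varphi,w}\geq cwm/2,\quad\text{on }V_\varphi.
\end{equation}
After shrinking $B$, Lemma \ref{ekl} shows that $s_\varphi$ has multiplicity at least $cm/2$ along every component of the base locus of $V_\varphi$ in $X^\circ$. Fix $\psi\in B$ such that $p=\psi(0)$ lies outside $\Sigma$ and satisfies Lemma \ref{conseq}(ii). By induction, for every $\varphi\in B$ over $p$, the base locus of $V_\varphi$ has dimension at most $f$ at $p$.

\medskip

{\it Step 3: two jets with high order of contact.} For an effective cycle $Z$ of pure dimension put
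\[e_{\varphi,j}(Z)=j^{-\dim Z}\,e(I_j;Z),\qquad I_j=(x_1^j,\dots,x_f^j,y_1,\dots,y_{n-f}),\]
where $e$ is the Samuel multiplicity at $p$. Monotonicity of mixed multiplicities under integral dependence gives
\[e_{\varphi,k}(Z)\leq e_{\varphi,w}(Z)\leq\mult_pZ,\qquad e_{\varphi,j}(Z\cdot D')\geq v_{\varphi,j}(D')\,e_{\varphi,j}(Z),\]
for an effective divisor $D'$ meeting $Z$ properly. Also $e_{\varphi,k}(X)=k^{f-n}$.

Let $\varphi\in B$ be general among the jets which agree with $\psi$ to order $w-1$. Then $v_{\varphi,w}=v_{\psi,w}$. Let $Z_0$ be one of the finitely many $f$-dimensional components of the base locus of $V_\psi$ through $p$. We claim that
\begin{equation}\label{old}
e_{\varphi,k}(Z_0)\leq(w/k)\mult_pZ_0\leq(4^n/w)\deg Z_0.
\end{equation}
Since $\mm^k$ is integral over $I_k$, it suffices to prove the first inequality for a fixed general curve section of $Z_0$ through $p$, and so for each of its branches. Let $o$ be the multiplicity of the branch. Either some $y_i$ has order $o$ on it, or some $x_i$ does. In the second case $y_1$ has order at most $wo$ for general $\varphi$, because we are free to add to $y_1$ any form of degree $w$ in $x$. In both cases $I_k$ has order at most $wo$, as required.

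Now cut $X$ successively with $n-f$ general members of $V_\varphi$, keeping only the components through $p$. The intersections are proper, by Step 2. By (\ref{order}), the resulting cycle has $e_{\varphi,k}\geq(cm/2)^{n-f}$, and its degree is at most $m^{n-f}$. So it has a component $Z$ with $e_{\varphi,k}(Z)\geq(c/2)^n\deg Z$. By (\ref{old}) and the choice of $w$, some member $D'$ of $V_\psi$ does not contain $Z$. Then
\[(cwm/2)(c/2)^n\deg Z\leq e_{\varphi,w}(Z\cdot D')\leq\mult_p(Z\cdot D')\leq4^nm\deg Z.\]
This contradicts the choice of $w$.
\end{proof}

\section{The movable cone}\label{cone}

\begin{prop}\label{round}
There is an absolute constant $C$ such that, for $R$ large and $\epsilon=C^{-n}$, the following holds. If $\|\beta\|\leq\epsilon$, then $\alpha+\beta$ is big, and it is nef on some minimal model of $X$.
\end{prop}

\begin{proof}
Assume first that $\alpha-\beta\in\Eff$. We prove the conclusion for all $\gamma=\alpha+u\beta$ with $0\leq u\leq2$. Consider the largest initial interval of $[0,2]$ on which
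\begin{equation}\label{boot}
1/2\leq\vol\gamma\leq2,\qquad d\vol_\gamma\geq\tfrac12\,d\vol_\alpha\ \text{ on }\Eff.
\end{equation}
On this interval $\gamma$ is nef on a minimal model, by Lemma \ref{model}, and finitely many models suffice. On such a model put
\[v=\gamma^n,\qquad d=\beta\gamma^{n-1},\qquad q=\beta^2\gamma^{n-2},\qquad h=2d^2/v-q.\]
These functions are continuous in $u$. For $q$ this is because two models on which $\gamma$ is nef have small morphisms to the ample model of $\gamma$, and a general complete intersection surface there misses the images of the exceptional loci. The Hodge index theorem gives $|q|\leq h$ and $d^2\leq vh$. Away from finitely many values of $u$,
\[v'=nd,\qquad d'=(n-1)q,\qquad q'=(n-2)\beta^3\gamma^{n-3}.\]

By (\ref{boot}), $v^{-1/n}\gamma$ is a limit of $(R/8)$-sparse polarizations. So Lemma \ref{conseq}(iv) gives, for every $L\in\Eff$,
\begin{equation}\label{two}
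|\beta L\gamma^{n-2}|\leq C\sqrt h\;L\gamma^{n-1},\qquad\beta^2L\gamma^{n-3}\leq Ch\;L\gamma^{n-1}.
\end{equation}
Apply the second inequality to $L=(\alpha-\beta)/(1+u)=\gamma/(1+u)-\beta$. As long as $h\leq1$, it gives $-\beta^3\gamma^{n-3}\leq Ch$, and therefore $h'\leq Cnh$. Hence $h\leq\epsilon^2e^{2Cn}$. On the other hand $|v'|\leq Cn\sqrt h$, and the first inequality in (\ref{two}) bounds the logarithmic derivative of $L\gamma^{n-1}$ by $Cn\sqrt h$, for every nonzero $L\in\Eff$. So, for $\epsilon$ of the stated form, $h$ stays below $1$ and (\ref{boot}) holds with a uniform margin. The interval is therefore all of $[0,2]$.

For general $\beta$, let $\tau\in(0,1]$ be the largest number with $\alpha\pm\tau\beta\in\Eff$. The case just treated shows that $\alpha\pm2\tau\beta$ are big. So $\tau=1$, and that case applies to $\beta$.
\end{proof}

\section{Bounding the Picard number}\label{picard}

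\subsection{A nef class isolating the diagonal.} Let $\pi:\tilde X\to X$ be a resolution on which the base ideal of the sections $s(p,\cdot)$, $p\in X$, is principal. Let $S\subset X^\circ$ be a general complete intersection surface of class proportional to $\alpha^{n-2}$, and put $a=\alpha|_S$. We divide all intersection numbers on $S$, and on varieties over $S$, by $\deg S$, so that $a^2=1$. Pullbacks are omitted from the notation. Let $\Delta\subset S\times\tilde X$ be the graph of $\pi$ over $S$. It is an irreducible surface, birational to $S$.

\begin{prop}\label{nef}
For $R$ large there are a closed set $\mathcal Z\subset S\times\tilde X$, a birational morphism $W\to S\times\tilde X$ from a projective manifold which is an isomorphism outside $\mathcal Z$, an effective $\R$-divisor $F$ on $W$ lying over $\mathcal Z$ and a nef class $b'$ on $\tilde X$, such that
\begin{itemize}
\item[i)] $(N+\kappa)a+b'-F$ is nef and $\pi^*\alpha-b'$ is effective;
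\item[ii)] $\mathcal Z$ is the union of $\Delta$, of a set of dimension at most one and of a set lying over finitely many points of $S$;
\item[iii)] for general $p\in S$ the fibre $W_p$ is the blow-up of $\tilde X$ at $p$, and $F|_{W_p}$ is $t$ times the exceptional divisor, with $t\geq1/4$.
\end{itemize}
\end{prop}

\begin{proof}
Remove from $s$ its fixed divisor on $\tilde X$. We get a section $\tilde s$ of $Nm\alpha\boxtimes mb'$, with $b'$ nef, such that $\tilde s(\cdot,q)\neq0$ for every $q\in\tilde X$. Let $k_0=\lfloor\nu/N\rfloor$, $k_1=\lfloor\nu/2\rfloor$ and
\[Z_k=\{(p,q)\in X^\circ\times\tilde X\mid\mult_p\tilde s(\cdot,q)>k\}.\]
We have $k_0\geq m/2N$. We use Proposition \ref{nag} with $\delta=1/2N^2$.

Let $Z\subset Z_{k_0}$ be a subvariety whose image in $X$ has dimension at least $n-1$. This image is not contained in $\Sigma$, so by Proposition \ref{nag} the map $Z\to\tilde X$ is generically finite onto its image. Thus $\dim Z\leq n$. Suppose that $\dim Z=n$. Then $Z$ dominates $\tilde X$, and $\mult_Z\tilde s>k_0$ by Lemma \ref{ekl}.

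We claim that $Z$ then dominates $X$ as well. Otherwise its image is a divisor $G$. The order of $\tilde s$ along $G\times\tilde X$ is at most $Nm/R$. Divide $\tilde s$ by that power of a local equation of $G$ and restrict to $\{p\}\times\tilde X$, for very general $p\in G$. This gives a member of $|m\alpha|$ with multiplicity at least $k_0-Nm/R\geq\delta m$ along the curve $Z_p$. These curves cover a dense subset of $X$, contradicting Proposition \ref{nag}.

In particular, for general $p$, the derivatives of $\tilde s$ in the first variable at $p$, of order at most $k_0$, span a subsystem of $|mb'|$ with finitely many base points. One of them is $p$, with multiplicity $\nu-k_0$. By B\'ezout's theorem $\nu-k_0\leq m$, so $k_1\leq m$. Suppose that $Z_{k_1}$ had an $n$-dimensional component dominating $X$, other than the graph of $\pi$. By Lemma \ref{ekl} it would give a second base point, with multiplicity at least $\nu/2-k_0\geq m/4$. B\'ezout's theorem would then give
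\[1\geq(1-1/N)^{2n}+4^{-n}\geq1-2\cdot8^{-n}+4^{-n},\]
which is false. So every component of $Z_{k_1}$ is the graph of $\pi$, or has dimension at most $n-1$, or has image of dimension at most $n-2$ in $X$. Hence $\mathcal Z=Z_{k_1}\cap(S\times\tilde X)$ satisfies (ii).

Let $\mathfrak a$ be the ideal on $S\times\tilde X$ generated by the derivatives of $\tilde s$ in the first variable of order at most $k_1$, in all directions of $X$. Its zero set is $\mathcal Z$. The sheaf $\mathfrak a\otimes(Nma+mb')$ is a quotient of the pullback of a bundle of differential operators, which is filtered by the bundles $S^jT|_S$ with $j\leq k_1$. The surface $S$ meets $\Sigma_0$ in a finite set. So by Lemma \ref{conseq}(iii) this bundle becomes nef after twisting by $m\kappa a$. Let $W$ be a resolution of the normalized blow-up of $\mathfrak a$, which is an isomorphism over its smooth locus, and let $mF$ be the divisor of $\mathfrak a$. Then (i) holds, and (iii) is Lemma \ref{conseq}(i).
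\end{proof}

\subsection{Norms.} Let $\eta$ be an ample class on the $(n+2)$-fold $W$, and $\Theta$ a product of $n$ nef classes with $\eta^2\Theta>0$. For $y\in H^{1,1}(W,\R)$ put
\[\|y\|_\Theta^2=2\,\frac{(y\eta\Theta)^2}{\eta^2\Theta}-y^2\Theta.\]
By the Hodge index theorem this is a seminorm, and $|yy'\Theta|\leq\|y\|_\Theta\|y'\|_\Theta$. If $y$ is nef, the last term can be dropped in an upper bound.

\begin{lem}\label{split}
Suppose that $\Theta=\eta\Theta'$ and that $\eta=\sum\theta_i$, with $\theta_i$ nef and $\theta_i\eta^2\Theta'>0$. Then $\sum_i\|y\|^2_{\theta_i\Theta'}\leq5\|y\|_\Theta^2$.
\end{lem}

\begin{proof}
We have $(y\eta\theta_i\Theta')^2\leq\|y\|_\Theta^2\|\theta_i\|_\Theta^2\leq2\|y\|_\Theta^2(\theta_i\eta^2\Theta')^2/\eta^3\Theta'$. So the first terms of the $\|y\|^2_{\theta_i\Theta'}$ add up to at most $4\|y\|_\Theta^2$. The second terms add up to $-y^2\Theta\leq\|y\|_\Theta^2$.
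\end{proof}

Let $P$ be another ample class. On $H^{2,2}(W,\R)$ put $Q(u,u')=uu'P^{n-2}$, and write $|y|=\|y\|_{\eta^2P^{n-2}}$. By the mixed Hodge-Riemann relations \cite{DN}, every $u$ has a $Q$-orthogonal decomposition
\[u=u_0+\eta y_0+\lambda\eta^2,\qquad u_0\eta P^{n-2}=0,\quad y_0\eta^3P^{n-2}=0,\]
and $Q$ is positive on the first and third summands and negative on the second. Changing the sign on the second summand gives a norm $|u|$ with $|Q(u,u')|\leq|u|\,|u'|$. Since $|u|^2=Q(u,u)+2|y_0|^2$ and $Q(u,\eta y_0)=-|y_0|^2$, we have
\begin{equation}\label{hr}
|u|^2\leq Q(u,u)+2M^2\quad\text{if }|Q(u,\eta y)|\leq M|y|\text{ for all }y.
\end{equation}

\subsection{Proof of Theorem \ref{core}} Let $r=\rho-1\geq1$, and let $\beta_1,\dots,\beta_r$ be an orthonormal basis of the classes of degree zero. On $S$ we have $\beta_ja=0$ and $\beta_i\beta_j=-\delta_{ij}$. Let $\epsilon$ be as in Proposition \ref{round}.

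\medskip

{\it Step 1: the classes.} Choose $\tilde X$ so that it also dominates minimal models on which the classes $\alpha\pm\epsilon\beta_j$ are nef. Let $B_j$ be the nef class on $\tilde X$ which is pulled back from $\alpha+\epsilon\beta_j$ on its model. By the negativity lemma, $\pi^*(\alpha+\epsilon\beta_j)-B_j$ is effective and exceptional. So $2\pi^*\alpha-B_j$ is pseudoeffective. The class $a_j=a+\epsilon\beta_j$ is nef on $S$, being the pushforward of $B_j|_\Delta$. For the same reason $2a-a_j$ is nef.

Let $b$ be an ample class on $\tilde X$, obtained by subtracting from $\pi^*\alpha$ a very small effective exceptional divisor. Put
\[c=b+\tfrac1r\textstyle\sum_jB_j,\qquad c'=c+b',\qquad A=a+c,\qquad L=(N+\kappa+1)a+c'.\]
The class $A$ is ample on $S\times\tilde X$. Add to $F$ a small effective exceptional divisor whose negative is ample over $S\times\tilde X$. Then, by Proposition \ref{nef}(i),
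\[P=L-F\]
is ample and $P-A/2$ is nef. Properties (ii) and (iii) are preserved. Finally let
\[\tau=r^{-1/2},\qquad\eta=A+\tau P.\]

Each of the nef classes just defined differs from $C^na+C\pi^*\alpha$ by a pseudoeffective class. Since $a^3=0$, all their intersection numbers on $W$, and on $\tilde X$, are at most $C^n$. Now let $\Theta$ be one of the products
\[P\eta P^{n-2}\qquad\text{or}\qquad\theta\theta'P^{n-2},\quad\theta\in\{a,a_j\},\quad\theta'\in\{b,B_j\}.\]
Since $\eta-a-b$ and $2P-a-b$ are nef, we have $\eta^2\Theta\geq C^{-n}$. Hence
\begin{equation}\label{Pnorm}
\|P\|_\Theta\leq C^n.
\end{equation}

Choose $\lambda_j$ so that $z_j=B_j-\lambda_jb$ satisfies $z_j\,c\,c'^{\,n-2}=0$ on $\tilde X$. Then $0\leq\lambda_j\leq C^n$. The class which we test against the diagonal is
\[z=\sum_j\epsilon\beta_j\boxtimes z_j=\sum_j(a_j-a)(B_j-\lambda_jb)\ \in\ H^{2,2}(S\times\tilde X,\R).\]
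Observe that $za=0$, and that $z$ vanishes on every fibre of the projection to $S$.

\medskip

{\it Step 2: the trace of the diagonal.} We have $zL^n=0$. The class $L^n-P^n$ is a multiple of $F$, so it pushes forward to a $2$-cycle supported on $\mathcal Z$. By Proposition \ref{nef}(ii), its components other than $\Delta$ lie in fibres over $S$, where $z$ vanishes. Restricting to a general fibre $W_p$ shows that the coefficient of $\Delta$ is $t^n$. Moreover $z\cdot\Delta=\sum_j\epsilon\beta_j(a_j-\lambda_ja)=-\epsilon^2r$. Therefore
\begin{equation}\label{trace}
Q(z,P^2)=t^n\epsilon^2r\geq C^{-n}r.
\end{equation}

\medskip

{\it Step 3: $z$ is primitive with respect to $A$.} We claim that $Q(z,Ay)=0$ for every $y\in H^{1,1}(W,\R)$. Each component of $F$ maps into a fibre over $S$, or onto a set of dimension at most two in $S\times\tilde X$. So $zAF=0$, and $Q(z,Ay)=zAL^{n-2}y$. Since $H^1(\tilde X,\R)=0$, the pushforward of $y$ is the sum of a class $y_S$ on $S$ and a class on $\tilde X$. Using $za=0$, we find
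\[zAL^{n-2}y=\sum_j\epsilon\,(\beta_jy_S)\,(z_j\,c\,c'^{\,n-2})=0.\]

\medskip

{\it Step 4: the norm of $z$.} The $\beta_j$ are orthonormal, so
\[Q(z,z)=-\epsilon^2\sum_jz_j^2c'^{\,n-2}\leq C^nr.\]
Apply Lemma \ref{split} to the decomposition $\eta=a+b+\frac1r\sum B_j+\tau P$. Then apply it to the other factor $\eta$, also splitting $a$ as $\frac12a_j+\frac12(2a-a_j)$. For any choice of $\theta_j\in\{a,a_j\}$ we obtain
\[\sum_j\|y\|^2_{\theta_jB_jP^{n-2}}\leq50\,r\,|y|^2,\qquad\|y\|^2_{\theta_jbP^{n-2}}\leq50\,|y|^2.\]
By Step 3, $Q(z,\eta y)=\tau\,Py\cdot zP^{n-2}$. Expand $z$ as a sum of products of nef classes, and use (\ref{Pnorm}) and the Cauchy-Schwarz inequality. This gives $|Q(z,\eta y)|\leq C^n\tau r\,|y|$. By (\ref{hr}),
\begin{equation}\label{znorm}
|z|^2\leq C^n(r+\tau^2r^2)\leq C^nr.
\end{equation}

\medskip

{\it Step 5: the norm of $P^2$.} Lemma \ref{split} gives $\|y\|^2_{P\eta P^{n-2}}\leq5\tau^{-1}|y|^2$. Together with (\ref{Pnorm}), this shows that $|Q(P^2,\eta y)|\leq C^n\tau^{-1/2}|y|$. Since $P^{n+2}\leq C^n$, inequality (\ref{hr}) gives $|P^2|^2\leq C^nr^{1/2}$. Combining this with (\ref{trace}) and (\ref{znorm}), we get
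\[C^{-n}r\leq Q(z,P^2)\leq|z|\,|P^2|\leq C^nr^{3/4}.\]
Hence $r\leq C^n$, for a new absolute constant $C$. \qed

\section{Boundedness and examples}

We can now prove the Main Theorem, in the following form.

\begin{thm}\label{main}
Let $C$ be the constant of Theorem \ref{core}, $n\geq3$ and $\rho>C^n$. There is a number $v(n,\rho)$ such that every Calabi-Yau variety $X$ of dimension $n$ and Picard number $\rho$ carries a big Weil divisor of volume at most $v(n,\rho)$. Moreover, there is a projective morphism of schemes of finite type such that every such $X$ is birational to a fibre $X'$ with canonical singularities and $K_{X'}\sim0$.
\end{thm}

\begin{proof}
By Theorem \ref{core}, no minimal model of $X$ has an $R(n)$-sparse polarization. So Proposition \ref{choice} gives the required big divisor $D$. Run a $D$-minimal model program. It ends with a variety $X'$ which is canonical and has $K_{X'}\sim0$, and on which $D$ is a nef and big Weil divisor with the same volume. Birkar's theorem \cite[Corollary 1.6]{Bir} says that klt projective varieties of dimension $n$ with $K\equiv0$, carrying a nef and big Weil divisor of volume at most $v$, form a bounded family.
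\end{proof}

\begin{cor}\label{hodge}
For $\rho>C^n$, the smooth Calabi-Yau varieties of dimension $n$ with $b_2=\rho$ have only finitely many Hodge diamonds.
\end{cor}

\begin{proof}
Since $h^{2,0}=0$, the Picard number is $b_2$. The Hodge polynomial of $X$ is the stringy $E$-function of $X'$ \cite{Bat}. After stratifying the base and passing to finite covers, the family in Theorem \ref{main} has a simultaneous log resolution. On each stratum the discrepancies and the Hodge numbers entering the $E$-function are constant.
\end{proof}

\begin{rem}
Suppose that $Y$ satisfies Definition \ref{cy}, except that its singularities are only canonical and need not be $\Q$-factorial. Then a $\Q$-factorial terminalization of $Y$ is Calabi-Yau. Its Picard number is the rank of the class group of $Y$ plus the number of crepant exceptional divisors. Theorem \ref{main} applies with this number as $\rho$. In the case of a geometric transition through such a $Y$, it is the Picard number of the resolution which matters.
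\end{rem}

The last example shows that, for large $n$, the range $\rho>C^n$ is far from empty. It is a quotient of one of the hypersurfaces studied by Esser, Totaro and Wang \cite{ETW}.

\begin{ex}\label{sylvester}
Let $s_0=2$ and $s_{i+1}=s_0\cdots s_i+1$ be Sylvester's sequence, and put $d=2s_0\cdots s_{n-1}$. Consider
\[Y=\{x_0^{s_0}+\dots+x_{n-1}^{s_{n-1}}+x_n^d+x_{n+1}^d=0\}\subset\PP(d/s_0,\dots,d/s_{n-1},1,1).\]
The weights add up to $d$, so $K_Y\sim0$. The hypersurface is quasi-smooth and well formed. Hence its smooth locus is simply connected, and it has no reflexive $p$-forms with $0<p<n$. The group $\Z/d$ acts on $(x_n,x_{n+1})$ with weights $(1,-1)$ and preserves the volume form. The quotient has transversal $A_{d-1}$ singularities along $x_n=x_{n+1}=0$, which give $d-1$ crepant divisors. So a $\Q$-factorial terminalization of the quotient is a Calabi-Yau variety with $\rho\geq d>2^{2^{n-1}}$.
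\end{ex}

\end{document}
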